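\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\essinf}{ess\,inf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The uniform dimension problem for L\'evy processes]
{Hitting operators and the uniform dimension problem for L\'evy processes}
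\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff dimension of the image $X(A)$ of a time set under a L\'evy process is in
general not determined by the dimension of $A$. In 1974, Hawkes and Pruitt gave linear
bounds for it which hold for all sets $A$ simultaneously. We find the optimal bounds of
this kind. For every L\'evy process in $\R^d$, with no assumption of symmetry, scaling or
transience, we describe the attainable pairs of positive dimensions
$(\dimh A,\dimh X(A))$ by two explicit formulas. More generally, we obtain the optimal
comparison of $\dimh X(A)$ with $\dimh Y(A)$ when $(X,Y)$ is a L\'evy process and $A$
runs over the subsets of an arbitrary Borel set. The proof carries the hitting operator
of J\"arvenp\"a\"a, Myllyoja and Seuret over to convex sets of measures.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper determines the best possible uniform bounds for the Hausdorff dimension of
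images under an arbitrary L\'evy process, a question which goes back to Hawkes and Pruitt
\cite{HP}. The method comes from recent work on random covering sets \cite{JMS}, and it
also applies when time is restricted to a given Borel set.

Some notation is needed first. We write $|\cdot|$ for the Euclidean norm, $\dimh$ for
Hausdorff dimension and $\|\mu\|$ for the total mass of a measure $\mu$. For a Borel set
$D\subseteq[0,1]$, the Borel probability measures $\nu$ with $\nu(D)=1$ form the space
$\mc P(D)$. L\'evy processes start from the origin, have c\`adl\`ag paths and are defined
on a complete probability space $(\Omega,\Pb)$. We use the convention
$\inf\emptyset=\infty$.

\begin{definition}
Let $Z=(X,Y)$ be a L\'evy process in $\R^d\times\R^{d'}$ and let $D\subseteq[0,1]$ be a
Borel set. The \emph{uniform profile} of $X$ relative to $Y$ on $D$ is the random function
\[
\Psi^{X|Y}_D(s):=\inf\{\dimh X(A)\mid A\subseteq D,\ \dimh Y(A)>s\},\qquad s>0.
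\]
\end{definition}

The sets $A$ may depend on the path, and $X$ and $Y$ need not be independent. In the
main example $Y(t)=t$. Then $\Psi^{X|Y}_D$ is the best lower bound for $\dimh X(A)$ in
terms of $\dimh A$, and $\Psi^{Y|X}_D$ encodes the best upper bound.

For a \emph{fixed} time set, the dimension of the image is well understood. Blumenthal
and Getoor \cite{BG} bounded it by means of their indices. Pruitt \cite{Pruitt} proved
that $\dimh X([0,1])$ is almost surely equal to
\begin{equation}\label{eq:gamma}
\gamma:=\sup\Bigl\{u\ge0\mid\int_0^1\E|X(t)|^{-u}\,dt<\infty\Bigr\},
\end{equation}
and Khoshnevisan and Xiao \cite{KX} computed $\dimh X(A)$ for every fixed Borel set $A$.
These results do not apply to sets which depend on the path, such as level sets or sets
of multiple times. For those one needs a \emph{uniform} result, with one null set for all
$A$. The first was Kaufman's theorem \cite{K69} that planar Brownian motion doubles the
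dimension of every time set. Let
$\beta:=\inf\{b>0\mid t^{-1/b}X(t)\to0\text{ almost surely as }t\to0\}$, which is the
upper index of \cite{BG} under the usual convention on the drift.

\begin{theorem}[Hawkes, Pruitt]\label{thm:HP}
Almost surely, $\dimh X(A)\le\beta\dimh A$ for all $A\subseteq[0,1]$. Equality holds for
all $A$ if $X$ is a nondegenerate strictly stable process of index $\beta\le d$. If $X$
is a subordinator with lower index $\underline\beta$, then also
$\dimh X(A)\ge\underline\beta\dimh A$ for all $A$.
\end{theorem}

Later work has gone in three directions. The first is to find lower bounds for more
processes. Hendricks \cite{H83} obtained one for transient symmetric L\'evy processes,
and Sun, Xiao, Xu and Zhai \cite{SXXZ} proved uniform results for Markov processes which
satisfy power-type estimates. The second concerns inverse images under real-valued
processes: see \cite{K85} for Brownian motion, \cite{SXY} for stable processes and
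\cite{PXY} for a class of symmetric processes. The third is to restrict time to a
deterministic set $D$. Balka and Peres \cite{BP} gave conditions on $D$ under which
Kaufman's theorem persists for linear (fractional) Brownian motion. We refer to
\cite{Xiao} for a survey of the older literature.

For a general L\'evy process, an identity like Kaufman's is impossible, because
$\dimh X(A)$ is not a function of $\dimh A$ \cite[p.~285]{HP}. Linear bounds cannot be
optimal either, as the example of Hendricks \cite{H72} shows. This leaves the following
problem, which to our knowledge has remained open.

\begin{problem}\label{prob}
Given a L\'evy process $X$, find the best upper and lower bounds for $\dimh X(A)$ in
terms of $\dimh A$ that hold almost surely for all $A$ simultaneously.
\end{problem}

For $0<s<1$ and $0<u<\gamma$, set
\begin{align}
L(s)&:=\liminf_{r\to0}\frac1{\log(1/r)}\,
 \log\frac{\int_0^1t^{-s}\,\Pb(|X(t)|\le r)\,dt}{\int_0^1\Pb(|X(t)|\le r)\,dt},
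 \label{eq:L}\\
L^*(u)&:=\liminf_{h\to0}\frac1{\log(1/h)}\,
 \log\Bigl(\frac1h\int_0^h\E|X(t)|^{-u}\,dt\Bigr).\label{eq:Lstar}
\end{align}
These functions are continuous and nondecreasing, and we extend them to $s=1$ and
$u=\gamma$ by their left limits. They solve Problem~\ref{prob}.

\begin{theorem}\label{thm:interval}
For every L\'evy process $X$ in $\R^d$, the following statements hold almost surely.
\begin{enumerate}
\item[i)] For all $A\subseteq[0,1]$, one has $\dimh X(A)\ge L(\dimh A)$ if $\dimh A>0$,
and $\dimh A\ge L^*(\dimh X(A))$ if $\dimh X(A)>0$.
\item[ii)] Whenever $0<s\le1$ and $0<u\le\gamma$ satisfy $u\ge L(s)$ and $s\ge L^*(u)$,
there is a Borel set $A\subseteq[0,1]$ with $\dimh A=s$ and $\dimh X(A)=u$.
\end{enumerate}
\end{theorem}

The two formulas are instances of one formula, valid for every pair $(X,Y)$ and every
$D$. Put $\phi(x):=(1+|x|)^{-d-1}$ for $x\in\R^d$.

\begin{definition}\label{def:Delta}
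For $\nu\in\mc P([0,1])$, $s\ge0$, $r>0$ and $t\in[0,1]$, let
\begin{align*}
G^s_r\nu(t)&:=\int\E\Bigl[\phi\Bigl(\frac{X(t)-X(t')}r\Bigr)
   \min\{1,|Y(t)-Y(t')|\}^{-s}\Bigr]\,d\nu(t'),\\
\Delta_\nu(s,t)&:=\liminf_{r\to0}
   \frac{\log\bigl(G^s_r\nu(t)/G^0_r\nu(t)\bigr)}{\log(1/r)}.
\end{align*}
Write $V_\sigma\nu(t):=\int\E|Y(t)-Y(t')|^{-\sigma}\,d\nu(t')$ and
$\mc E_\sigma(\nu):=\int V_\sigma\nu\,d\nu$. We call $\nu$ \emph{$s$-admissible} if
$\mc E_\sigma(\nu)<\infty$ for some $s<\sigma<d'$, and we set
\[
\Delta_D^{X|Y}(s):=\inf\Bigl\{\essinf_{t\sim\nu}\Delta_\nu(s,t)\mid
   \nu\in\mc P(D)\text{ is $s$-admissible}\Bigr\}.
\]
\end{definition}

Roughly speaking, $G^0_r\nu(t)$ is the $\nu$-mass of the set of times at which $X$ is
within distance $r$ of $X(t)$. The ratio $G_r^0\nu(t)/G_r^s\nu(t)$ estimates the
$s$-capacity of the image of this set under $Y$. The main result of the paper is the
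following.

\begin{theorem}\label{thm:main}
For every L\'evy process $(X,Y)$ and every Borel set $D\subseteq[0,1]$, almost surely
\[
\Psi_D^{X|Y}(s)=\Delta_D^{X|Y}(s)\quad\text{for all }s>0.
\]
\end{theorem}

Thus the uniform profile is deterministic and depends only on the laws of the variables
$Z(t)$. Other choices of the pair give optimal uniform bounds for graphs, or compare two
projections of one process. We drop the superscript $X|Y$ when no confusion is possible.

The main difficulty is the inequality $\Psi_D\ge\Delta_D$. The number $\Delta_D(s)$ is
defined by testing one deterministic measure at a time, and each measure gives
information only on a set of full measure. The sets $A$, however, are random and may be
negligible for any measure chosen in advance.

J\"arvenp\"a\"a, Myllyoja and Seuret \cite{JMS} faced a similar gap when deciding whether
a random limsup set meets a compact set $K$. Their \emph{hitting operator} discards the
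relatively open parts of $K$ which are hit too rarely, and they iterate it along the
countable ordinals until it reaches a fixed point. A nonempty fixed point is hit, and
everything discarded on the way is missed. We follow this scheme, with one change.
Hausdorff dimension is not seen by Baire category on the time axis, so our operator acts
on closed convex sets $\mc K$ of measures of bounded energy:
\[
\mc J(\mc K):=\bigcap_{m=1}^\infty\overline{\mc K\cap\mc G_m},
\]
where the $\mc G_m$ are open convex sets of measures. A nonempty fixed point contains a
measure with small $\Delta_\nu$. For each discarded piece, the minimax theorem yields one
deterministic time set which is charged by all measures in the piece and on which the
uniform lower bound holds. Derivations on convex sets of measures also appear in the
theory of sets of uniqueness, see \cite{DSR}. Kernels such as those in
Definition~\ref{def:Delta} come from the dimension profiles of \cite{FH,KSX}.

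Section~\ref{sec:operators} develops the hitting operators. The inequality
$\Psi_D\ge\Delta_D$ is proved in Section~\ref{sec:lower} and its optimality in
Section~\ref{sec:optimal}. In Section~\ref{sec:appl}, we deduce
Theorem~\ref{thm:interval} and compute two examples. Section~\ref{sec:remarks} collects
some remarks and open questions.

\section{Hitting operators on sets of measures}\label{sec:operators}

Let $\psi(y):=(1+|y|)^{-d'-1}$ for $y\in\R^{d'}$. For integers $n,k\ge0$ and $|t|\le1$,
put
\[
\kappa_n(t):=\E\,\phi(2^nX(|t|)),\qquad
\kappa_{n,k}(t):=\E\bigl[\phi(2^nX(|t|))\,\psi(2^kY(|t|))\bigr].
\]
These functions are continuous because $Z$ is continuous in probability. For a finite
measure $\mu$ on $[0,1]$, we write $U_n\mu:=\kappa_n*\mu$ and
$U_{n,k}\mu:=\kappa_{n,k}*\mu$. The constants $c,C>0$ may change from line to line and
depend on the law of $Z$ and on fixed parameters, but never on $n$, $k$ or $\mu$. We write
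$a\asymp b$ if $ca\le b\le Ca$.

Since $\phi(2x)\ge2^{-d-1}\phi(x)$, the lower limit defining $\Delta_\nu$ may be taken
along $r=2^{-n}$. For the same reason, every $\mu\in\mc P([0,1])$ satisfies
\begin{equation}\label{eq:range}
c\,2^{-n(d+1)}\le U_n\mu=G^0_{2^{-n}}\mu\le1\quad\text{on }[0,1].
\end{equation}

\subsection{Covering estimates}

Let $\mc Q_n$ and $\mc R_k$ be the half-open dyadic cubes of side $2^{-n}$ in $\R^d$ and
of side $2^{-k}$ in $\R^{d'}$, respectively. For a Borel set $E\subseteq[0,1]$, define
\begin{align*}
N_n(E)&:=\#\{Q\in\mc Q_n\mid X(E)\cap Q\ne\emptyset\},\\
N_{n,k}(E)&:=\max_{Q\in\mc Q_n}\#\{R\in\mc R_k\mid Z(E)\cap(Q\times R)\ne\emptyset\}.
\end{align*}
These are random variables by the measurable projection theorem. Part i) of the next
lemma is a first entrance estimate of the kind used in \cite{KSX}. In part ii) we obtain
a geometric tail by repeated stopping, as in \cite{HP,BP}.

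\begin{lemma}\label{lem:cover}
Let $\mu$ be a finite measure on $[0,1]$ and let $E\subseteq[0,1]$ be a Borel set.
\begin{enumerate}
\item[i)] If $U_n\mu\ge1$ on $E$, then $\E N_n(E)\le C\|\mu\|$.
\item[ii)] If $U_{n,k}\mu\ge1$ and $U_n\mu\le H$ on $E$, then
$\E N_{n,k}(E)\le CH\log(2+\|\mu\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a countable set $E'\subseteq E$ such that every point of $E\setminus E'$ is a
decreasing limit of points of $E'$. By right continuity,
$Z(E)\subseteq\overline{Z(E')}$, so the counts for $E$ are at most $3^{d+d'}$ times those
for $E'$. By monotone convergence, we may therefore assume that $E$ is finite and
nonempty.

Consider the potential which is assumed to be at least $1$. Let $E^+$ be the set of
$t\in E$ at which $\mu|_{[t,1]}$ contributes at least $\frac12$ to it, and define $E^-$
in the same way with $\mu|_{[0,t]}$. Then $E=E^+\cup E^-$. The process
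$Z(1-t)-Z(1)$ has the finite-dimensional distributions of $-Z$, whose kernels are those of
$Z$, and a translation of space changes the counts by at most a bounded factor. Hence
time reversal reduces the estimates for $E^-$ to those for $E^+$, and it suffices to treat
$E^+$.

Let $x_Q$ and $y_R$ be the centres of $Q\in\mc Q_n$ and $R\in\mc R_k$, and put
\[
g_Q(t):=\phi\bigl(2^n(X(t)-x_Q)\bigr),\qquad h_R(t):=\psi\bigl(2^k(Y(t)-y_R)\bigr).
\]
Then $\sum_Qg_Q\le C$ and $\sum_Rh_R\le C$. Let $(\mc F_t)$ be the filtration of $Z$ and
let $\tau$ be a stopping time with values in $E^+\cup\{\infty\}$. Bounded translations
change $\phi$ and $\psi$ by bounded factors, so the Markov property gives
\begin{equation}\label{eq:markov}
\E\Bigl[\int_{[\tau,1]}g_Q\,d\mu\Bigm|\mc F_\tau\Bigr]
\asymp\int_{[\tau,1]}\kappa_n(t-\tau)\,d\mu(t)
\quad\text{on }\{\tau<\infty,\ X(\tau)\in Q\}.
\end{equation}
The same holds with $g_Qh_R$ and $\kappa_{n,k}$ on $\{\tau<\infty,\ Z(\tau)\in Q\times R\}$.

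For i), apply \eqref{eq:markov} to the first time in $E^+$ at which $X$ lies in $Q$. This
gives $\Pb(X(E^+)\cap Q\ne\emptyset)\le C\,\E\int g_Q\,d\mu$. Summing over $Q$ proves i).

For ii), note that $H\ge U_n\mu\ge U_{n,k}\mu\ge1$ on $E$. Fix $Q$, let $\tau_R$ be the
first time in $E^+$ at which $Z$ lies in $Q\times R$, and let $S_Q$ be the number of $R$
with $\tau_R<\infty$. The finite times $\tau_R$ are distinct. By the definition of $E^+$,
\[
\E\Bigl[\int_{[\tau_R,1]}g_Qh_R\,d\mu\Bigm|\mc F_{\tau_R}\Bigr]\ge c
\quad\text{on }\{\tau_R<\infty\}.
\]
Let $\tau$ be the $l$-th smallest of the times $\tau_R$. Since
$B\cap\{\tau\le\tau_R\}\in\mc F_{\tau_R}$ for $B\in\mc F_\tau$, summing over $R$ and using
\eqref{eq:markov} shows that, on $\{S_Q\ge l\}=\{\tau<\infty\}$,
\[
\E[S_Q-l+1\mid\mc F_\tau]
\le C\,\E\Bigl[\int_{[\tau,1]}g_Q\,d\mu\Bigm|\mc F_\tau\Bigr]\le C_1H.
\]
Put $a:=\lceil2C_1H\rceil$ and take $l=ia+1$. Markov's inequality gives
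$\Pb(S_Q>(i+1)a)\le\frac12\Pb(S_Q>ia)$ for all $i\ge0$. By i),
$\sum_Q\Pb(S_Q>0)\le C\|\mu\|$. Therefore
\[
\E\max_QS_Q\le a\sum_{i=0}^\infty\min\{1,C2^{-i}\|\mu\|\}\le CH\log(2+\|\mu\|).\qedhere
\]
\end{proof}

\subsection{Dimension estimates on rigid sets}

For the rest of this section, fix $0<s<d'$ and $v>0$.

\begin{definition}
A Borel set $E\subseteq[0,1]$ is \emph{rigid} if, almost surely, every $A\subseteq E$ with
$\dimh Y(A)>s$ satisfies $\dimh X(A)\ge v$.
\end{definition}

Countable unions of rigid sets are rigid, by the countable stability of Hausdorff
dimension. We now construct a supply of such sets. Give $\mc P:=\mc P([0,1])$ the weak
topology, and let $\Pi$ be the compact convex space of Borel probability measures on
$\mc P$. For $m\in\N$ and $\mu\in\mc P$, let $T_m(\mu)$ be the set of $t\in[0,1]$ such
that, for every $n\ge m$, there is $0\le k\le mn$ with
\begin{equation}\label{eq:T}
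U_{n,k}\mu(t)\ge2^{nv-ks}\,U_n\mu(t).
\end{equation}
The sets $T_m(\mu)$ increase with $m$. Both sides of \eqref{eq:T} are continuous in
$(\mu,t)$, so
\[
\Gamma_m:=\{(\mu,t)\in\mc P\times[0,1]\mid t\in T_m(\mu)\}
\]
is closed.

\begin{lemma}\label{lem:T}
Let $\mu\in\mc P$ and $s<\sigma<d'$. If $V_\sigma\mu(t)<\infty$ and $\Delta_\mu(s,t)>v$,
then $t\in T_m(\mu)$ for some $m$.
\end{lemma}

\begin{proof}
We have $\min\{1,|y|\}^{-s}\le1+C\sum_{k\ge0}2^{ks}\psi(2^ky)$. Hence there is $\ep>0$
such that, for all large $n$,
\begin{equation}\label{eq:split}
2^{n(v+\ep)}U_n\mu(t)\le G^s_{2^{-n}}\mu(t)
\le U_n\mu(t)+C\sum_{k=0}^\infty2^{ks}U_{n,k}\mu(t).
\end{equation}
Since $\psi(y)\le|y|^{-\sigma}$, we also have
$U_{n,k}\mu(t)\le2^{-k\sigma}V_\sigma\mu(t)$. Choose an integer
$\Lambda>(d+1)/(\sigma-s)$. By \eqref{eq:range}, the terms with $k>\Lambda n$ contribute
at most $U_n\mu(t)$ to \eqref{eq:split} when $n$ is large. If \eqref{eq:T} fails for all
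$k\le\Lambda n$, it follows that $2^{n(v+\ep)}\le2+C(\Lambda n+1)2^{nv}$. This is
impossible for large $n$.
\end{proof}

\begin{proposition}\label{prop:rigid}
For every $m\in\N$ and $\pi\in\Pi$, the set
\[
T_{m,\pi}:=\{t\in[0,1]\mid f(t)>0\},\quad\text{where }
f(t):=\pi(\{\mu\mid t\in T_m(\mu)\}),
\]
is rigid. In particular, $T_m(\mu)$ is rigid for every $\mu\in\mc P$.
\end{proposition}

\begin{proof}
For $n\ge m$, $0\le k\le mn$ and $j\ge0$, let $E_{n,k,j}(\mu)$ be the set of $t$
satisfying \eqref{eq:T} and $2^{-j-1}<U_n\mu(t)\le2^{-j}$. By \eqref{eq:range}, it is
empty unless $j\le Cn$. For each $n\ge m$, these sets cover $T_m(\mu)$.
Lemma~\ref{lem:cover} ii), applied to the measure $2^{j+1+ks-nv}\mu$ with
$H=2^{1+ks-nv}$, gives
\[
\E N_{n,k}(E_{n,k,j}(\mu))\le Cn\,2^{ks-nv}.
\]
Thus the quantity
\[
S_n(\mu):=\sum_{k=0}^{mn}\sum_j2^{-ks}N_{n,k}(E_{n,k,j}(\mu))
\]
satisfies $\E S_n(\mu)\le Cn^32^{-nv}$. The set of $(\omega,\mu)$ for which
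$Z(E_{n,k,j}(\mu))$ meets a given box is the projection of a measurable subset of
$\Omega\times\mc P\times[0,1]$. So $S_n$ is measurable for the completion of
$\Pb\times\pi$. By Fubini's theorem and the Borel--Cantelli lemma, almost surely, for
every $\ep>0$,
\begin{equation}\label{eq:Sn}
\int S_n(\mu)\,d\pi(\mu)\le2^{-n(v-\ep)}\quad\text{for all large }n.
\end{equation}

Fix such a path, and let $A\subseteq T_{m,\pi}$ with $\dimh Y(A)>s$. Choose a Borel set
$F\supseteq X(A)$ with $\dimh F=\dimh X(A)$, and put $A':=T_{m,\pi}\cap X^{-1}(F)$. The
set $Y(A')$ is analytic and has dimension larger than $s$. By \cite{Davies} and
Frostman's lemma, it carries a nonzero finite measure giving mass at most $2^{-ks}$ to
each $R\in\mc R_k$, $k\ge0$. By the Jankov--von Neumann theorem
\cite[Theorem~18.1]{Kechris}, this measure equals $Y_*\theta$ for a measure $\theta$ on
$A'$. For $n\ge m$, $Q\in\mc Q_n$ and $\mu\in\mc P$, the definition of $S_n$ gives
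\[
\theta\bigl(T_m(\mu)\cap X^{-1}(Q)\bigr)\le S_n(\mu).
\]
Integrating with respect to $\pi$ and using \eqref{eq:Sn}, we obtain
$\int_{X^{-1}(Q)}f\,d\theta\le2^{-n(v-\ep)}$ for large $n$. The measure $X_*(f\theta)$ is
nonzero and is carried by $F$. The mass distribution principle yields $\dimh F\ge v-\ep$
for every $\ep>0$.
\end{proof}

\subsection{The hitting operators and their fixed points}

Give $D$ a Polish topology which is finer than the Euclidean one and has the same Borel
sets \cite[Theorem~13.1]{Kechris}. With the corresponding weak topology, $\mc P(D)$ is
Polish and its inclusion in $\mc P$ is continuous. For $s<\sigma<d'$ and $b>0$, let
\[
\mc M_{\sigma,b}:=\{\nu\in\mc P(D)\mid\mc E_\sigma(\nu)\le b\}.
\]
This set is closed, because the kernel $\E|Y(|t|)|^{-\sigma}$ is an increasing limit of
bounded continuous kernels. It is convex, because $\mc E_\sigma(\nu)$ is the expected
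Riesz $\sigma$-energy of $Y_*\nu$ and the Riesz kernel is positive definite.

Since $\Gamma_m$ is closed, the function
\[
\Phi_m(\pi,\nu):=(\pi\times\nu)(\Gamma_m)
\]
is upper semicontinuous on $\Pi\times\mc P(D)$. It is affine in each variable. As $\Pi$
is compact, the set
\[
\mc G_m:=\Bigl\{\nu\in\mc P(D)\mid\max_{\pi\in\Pi}\Phi_m(\pi,\nu)<\tfrac1m\Bigr\}
\]
is open and convex.

\begin{definition}
For a closed convex set $\mc K\subseteq\mc M_{\sigma,b}$, the \emph{hitting operator} is
given by
\[
\mc J(\mc K):=\{\nu\in\mc K\mid\mc U\cap\mc K\cap\mc G_m\ne\emptyset
\text{ for all }m\text{ and all neighbourhoods }\mc U\text{ of }\nu\}.
\]
Set $\mc K^0:=\mc M_{\sigma,b}$, $\mc K^{\xi+1}:=\mc J(\mc K^\xi)$, and
$\mc K^\lambda:=\bigcap_{\xi<\lambda}\mc K^\xi$ for limit ordinals $\lambda$.
\end{definition}

The set $\mc J(\mc K)=\bigcap_m\overline{\mc K\cap\mc G_m}$ is again closed and convex,
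so the iteration is well defined. At each step where the sequence decreases strictly,
some member of a fixed countable base ceases to meet it. As in
\cite[Section~2.1]{JMS}, there is therefore a countable ordinal $\xi_0$ with
$\mc J(\mc K^{\xi_0})=\mc K^{\xi_0}$.

\begin{proposition}\label{prop:fixed}
If $\mc K^{\xi_0}\ne\emptyset$, then $\Delta_D(s)\le v$.
\end{proposition}

\begin{proof}
Each $\mc G_m\cap\mc K^{\xi_0}$ is open and dense in the Polish space $\mc K^{\xi_0}$. By
Baire's theorem, some $\nu\in\mc K^{\xi_0}$ belongs to every $\mc G_m$. Taking for $\pi$
the Dirac mass at $\nu$, we find that $\nu(T_m(\nu))<\frac1m$ for all $m$. These sets
increase with $m$, so their union is $\nu$-null. Since $V_\sigma\nu<\infty$ almost
everywhere, Lemma~\ref{lem:T} shows that $\Delta_\nu(s,t)\le v$ for $\nu$-almost all $t$.
\end{proof}

For the discarded measures we use Ky Fan's minimax theorem \cite[Theorem~2]{Fan} in the
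following form. Let $\Pi$ be compact and convex, let $\mc C$ be convex, and let
$\Phi\colon\Pi\times\mc C\to\R$ be affine in each variable and upper semicontinuous in
the first. Then $\max_{\Pi}\inf_{\mc C}\Phi=\inf_{\mc C}\max_{\Pi}\Phi$.

\begin{proposition}\label{prop:discard}
There is a rigid set $E$ such that $\nu(E)>0$ for every
$\nu\in\mc M_{\sigma,b}\setminus\mc K^{\xi_0}$.
\end{proposition}

\begin{proof}
Let $\mc K$ be closed and convex. Each point of $\mc K\setminus\mc J(\mc K)$ has a convex
open neighbourhood $\mc U$ such that $\mc C:=\mc U\cap\mc K$ misses some $\mc G_m$. This
means that $\inf_{\mc C}\max_\Pi\Phi_m\ge\frac1m$. By the minimax theorem, there is one
$\pi\in\Pi$ with $\Phi_m(\pi,\nu)\ge\frac1m$ for all $\nu\in\mc C$. Consequently, every
$\nu\in\mc C$ charges $T_{m,\pi}$, which is rigid by Proposition~\ref{prop:rigid}. By the
Lindel\"of property, countably many such sets $\mc C$ cover
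$\mc K\setminus\mc J(\mc K)$. Hence one rigid set is charged by all measures in
$\mc K\setminus\mc J(\mc K)$.

Apply this to $\mc K=\mc K^\xi$ for each $\xi<\xi_0$, and let $E$ be the union of the
resulting rigid sets. It is rigid because $\xi_0$ is countable. No measure is lost at a
limit ordinal, so each $\nu\in\mc M_{\sigma,b}\setminus\mc K^{\xi_0}$ lies in
$\mc K^\xi\setminus\mc J(\mc K^\xi)$ for some $\xi<\xi_0$.
\end{proof}

\section{Proof of the lower bound in Theorem~\ref{thm:main}}\label{sec:lower}

We need the following consequence of \cite[Theorem~2.2]{KX}. The energy is written there
in Fourier form, and equals a constant multiple of $\mc E_\sigma$.

\begin{theorem}[Khoshnevisan, Xiao]\label{thm:KX}
Let $G\subseteq[0,1]$ be a Borel set and let $0<\sigma<d'$. If $\mc E_\sigma(\nu)=\infty$
for all $\nu\in\mc P(G)$, then $\dimh Y(G)\le\sigma$ almost surely.
\end{theorem}

\begin{proposition}\label{prop:lower}
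For every $s>0$, almost surely $\Psi_D(s)\ge\Delta_D(s)$.
\end{proposition}

\begin{proof}
If $s\ge d'$, both sides are infinite. Let $s<d'$. It is enough to show that $D$ is rigid
whenever $0<v<\Delta_D(s)$. By Proposition~\ref{prop:fixed}, the fixed point
$\mc K^{\xi_0}$ is empty for all $s<\sigma<d'$ and $b>0$. Let $E$ be the union of the
rigid sets given by Proposition~\ref{prop:discard} for rational $\sigma$ and $b$. Then
$E$ is rigid, and it is charged by every $s$-admissible $\nu\in\mc P(D)$. Thus
$D\setminus E$ carries no $s$-admissible measure. By Theorem~\ref{thm:KX},
$\dimh Y(D\setminus E)\le s$ almost surely, so $D\setminus E$ is rigid as well.
\end{proof}

\section{Optimality of the lower bound}\label{sec:optimal}

We now construct sets whose images under $X$ are as small as Theorem~\ref{thm:main}
predicts. We thin a measure at random, keeping only a few fibres of $X$ and raising their
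weights, in such a way that the energy barely increases. Iterations with this kind of
energy control are used for limsup sets in \cite[Lemma~1.4]{EJJ}, and random reweighting
is used in \cite[Section~2.2]{JMS}.

\subsection{Sets with small images}

\begin{proposition}\label{prop:upper}
Let $s>0$ and $v>\Delta_D(s)$. Almost surely, there is a compact set $A\subseteq D$ with
$\dimh Y(A)\ge s$ and $\dimh X(A)\le v$.
\end{proposition}

\begin{proof}
Choose an $s$-admissible $\nu\in\mc P(D)$ and $0<v_0<v$ such that
$D_0:=\{t\in D\mid\Delta_\nu(s,t)<v_0\}$ has positive $\nu$-measure. Choose $\ep>0$ and
$v_2$ with $v_1:=v_0+4\ep<v_2<v$. Put
\[
K(t,t'):=\min\{1,|Y(t)-Y(t')|\}^{-s},\qquad I(\theta):=\iint K\,d\theta\,d\theta,
\]
and let $F_n(t)$ be the set of $t'\in[0,1]$ such that $X(t')$ and $X(t)$ lie in the same
cube of $\mc Q_n$. Almost surely, $I(\nu)<\infty$.

\smallskip
\emph{Step 1: estimates for the fibres.} The indicator of $\{t'\in F_n(t)\}$ is at most
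$C\phi(2^n(X(t)-X(t')))$. Hence
$\E\int_{F_n(t)}K(t,t')\,d\nu(t')\le CG^s_{2^{-n}}\nu(t)$. By Markov's inequality, the
Borel--Cantelli lemma and Fubini's theorem, almost surely, for $\nu$-almost all $t$,
\begin{equation}\label{eq:a}
\int_{F_n(t)}K(t,t')\,d\nu(t')\le2^{\ep n}G^s_{2^{-n}}\nu(t)\quad\text{for all large }n.
\end{equation}

Next, let $E_{n,j}:=\{t\mid2^{-j-1}<U_n\nu(t)\le2^{-j}\}$. By \eqref{eq:range}, the sets
with $0\le j\le Cn$ cover $[0,1]$. Lemma~\ref{lem:cover} i) gives
$\E N_n(E_{n,j})\le C2^j$. So, almost surely, $N_n(E_{n,j})\le2^{\ep n+j}$ for all large
$n$ and all $j$. For such a path and \emph{any} finite measure $\theta$, the points
$t\in E_{n,j}$ with $\theta(F_n(t))<2^{-2\ep n-j}$ form a set of $\theta$-measure at most
$2^{-\ep n}$. These bounds are summable over $j\le Cn$ and $n$. Therefore, for
$\theta$-almost all $t$,
\begin{equation}\label{eq:b}
\theta(F_n(t))\ge2^{-2\ep n}U_n\nu(t)\quad\text{for all large }n.
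\end{equation}

From now on, fix a path with these properties. By Lusin's theorem, there is a compact set
$A_0\subseteq D_0$ with $\nu(A_0)>0$ on which $Z$ is continuous. Let $\mc A$ be the set of
probability measures on $A_0$ which have a bounded density with respect to $\nu$. For
$t\in D_0$, one has $G^s_{2^{-n}}\nu(t)\le2^{nv_0}U_n\nu(t)$ for infinitely many $n$.
Together with \eqref{eq:a} and \eqref{eq:b}, this shows that, for each $\theta\in\mc A$
and $\theta$-almost all $t$,
\begin{equation}\label{eq:good}
\int_{F_n(t)}K(t,t')\,d\theta(t')\le2^{nv_1}\theta(F_n(t))
\end{equation}
holds for infinitely many $n$.

\smallskip
\emph{Step 2: thinning.} We claim that, for $\theta\in\mc A$ and $0<\eta<\frac14$, there
is $\theta'\in\mc A$ with $\spt\theta'\subseteq\spt\theta$ and
\begin{equation}\label{eq:thin}
I(\theta')\le\Bigl(\frac{1+\eta}{1-2\eta}\Bigr)^2I(\theta),\qquad
\mc H^v_\infty(X(\spt\theta'))\le\eta,
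\end{equation}
where $\mc H^v_\infty$ is the Hausdorff content.

Let $n_0$ be large. For $n\ge n_0$, let $B_n$ be the set of $t$ for which $n$ is the first
integer not below $n_0$ that satisfies \eqref{eq:good}. Choose $n_1$ such that
$B:=B_{n_0}\cup\dots\cup B_{n_1}$ has $\theta(B)\ge1-\eta$. For $n_0\le n\le n_1$ and
$Q\in\mc Q_n$, put
\[
\theta_Q:=\theta|_{B_n\cap X^{-1}(Q)},\qquad p_Q:=\min\{1,2^{nv_2}\theta(X^{-1}(Q))\},
\]
and retain only the finitely many $Q$ with $\theta_Q\ne0$. On an auxiliary probability
space, with expectation $\E'$, take independent Bernoulli variables $\zeta_Q$ with means
$p_Q$, and set $\tilde\theta:=\sum_Q\zeta_Qp_Q^{-1}\theta_Q$.

By \eqref{eq:good}, $I(\theta_Q)\le2^{nv_1}\theta(X^{-1}(Q))\|\theta_Q\|$ for
$Q\in\mc Q_n$. Hence
\[
\sum_{Q:\,p_Q<1}p_Q^{-1}I(\theta_Q)\le2^{-n_0(v_2-v_1)}=:\delta.
\]
By independence, $\E'I(\tilde\theta)\le I(\theta)+\delta$. The mass $\|\tilde\theta\|$
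has mean $\theta(B)$. Its variance is at most $\delta$, because $K\ge1$ implies
$\|\theta_Q\|^2\le I(\theta_Q)$. Finally,
\[
\E'\sum_Q\zeta_Q(\operatorname{diam}Q)^v\le C\sum_{n\ge n_0}2^{-n(v-v_2)}.
\]
Markov's inequality gives $I(\tilde\theta)\le(1+\eta)(I(\theta)+\delta)$ with probability
at least $\eta/(1+\eta)$. The probability that $\|\tilde\theta\|<1-2\eta$ or
$\sum_Q\zeta_Q(\operatorname{diam}Q)^v>\eta$ tends to zero as $n_0\to\infty$. For large
$n_0$, we also have $\delta\le\eta\le\eta I(\theta)$. So there is an outcome with
\[
I(\tilde\theta)\le(1+\eta)^2I(\theta),\qquad\|\tilde\theta\|\ge1-2\eta,\qquad
\sum_Q\zeta_Q(\operatorname{diam}Q)^v\le\eta.
\]
Let $\theta':=\tilde\theta/\|\tilde\theta\|$. Since $X$ is continuous on $A_0$, the
closures of the cubes with $\zeta_Q=1$ cover $X(\spt\theta')$. This proves
\eqref{eq:thin}.

\smallskip
\emph{Step 3: iteration.} Start from $\theta_0:=\nu|_{A_0}/\nu(A_0)$, and obtain
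$\theta_j$ from $\theta_{j-1}$ by Step~2 with $\eta=2^{-j-2}$. Then
$\sup_jI(\theta_j)<\infty$, and the compact set $A:=\bigcap_j\spt\theta_j$ satisfies
$\mc H^v_\infty(X(A))=0$. Let $\theta_\infty$ be a weak limit point of $(\theta_j)$. It
is a probability measure on $A$, and $I(\theta_\infty)<\infty$ because $K$ is lower
semicontinuous on $A_0\times A_0$. Thus $Y_*\theta_\infty$ has finite $s$-energy, and
$\dimh Y(A)\ge s$.
\end{proof}

\subsection{Completion of the proof}

\begin{lemma}\label{lem:convex}
If $0<s<s'<\sigma$ and $V_\sigma\nu(t)<\infty$, then
\[
0\le\frac{s'}s\,\Delta_\nu(s,t)\le\Delta_\nu(s',t)
\le\Delta_\nu(s,t)+(d+1)\frac{s'-s}{\sigma-s}.
\]
Consequently, $\Delta_D$ is nondecreasing and right continuous, and $\Delta_D(s)/s$ is
nondecreasing.
\end{lemma}

\begin{proof}
The function $s\mapsto\log(G^s_r\nu(t)/G^0_r\nu(t))$ is nonnegative, vanishes at $0$ and
is convex by H\"older's inequality. We have $G^\sigma_r\nu(t)\le1+V_\sigma\nu(t)$. By
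\eqref{eq:range}, the value of the function at $\sigma$ is therefore at most
$(d+1)\log(1/r)+O(1)$. The inequalities follow. For the last statement, note that a
measure is $s$-admissible if and only if it is $s'$-admissible for some $s'>s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $s>0$ and $v>\Delta_D(s)$. By Lemma~\ref{lem:convex}, $v>\Delta_D(s')$ for some
$s'>s$. Proposition~\ref{prop:upper}, applied with $s'$, gives $\Psi_D(s)\le v$ almost
surely. Together with Proposition~\ref{prop:lower}, this shows that, almost surely,
$\Psi_D=\Delta_D$ at all positive rationals. For every path, $\Psi_D$ is nondecreasing
and right continuous by its definition. So is $\Delta_D$, and the two functions agree
everywhere.
\end{proof}

\section{Application to the attainable pairs of dimensions}\label{sec:appl}

\subsection{General time sets}

We write $g(s-)$ for the left limit of a monotone function $g$ at $s$.

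\begin{corollary}\label{cor:pairs}
Almost surely, the following are equivalent for all $s,u>0$:
\begin{enumerate}
\item[i)] some $A\subseteq D$ satisfies $\dimh Y(A)=s$ and $\dimh X(A)=u$;
\item[ii)] $u\ge\Delta_D^{X|Y}(s-)$ and $s\ge\Delta_D^{Y|X}(u-)$.
\end{enumerate}
The set in {\rm i)} may be chosen to be a Borel set.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main}, applied to $(X,Y)$ and to $(Y,X)$, shows that i) implies ii).
Assume ii), and let $0<s'<s''<s$. By Lemma~\ref{lem:convex},
\[
\Delta_D^{X|Y}(s')\le\frac{s'}{s''}\,\Delta^{X|Y}_D(s'')<u.
\]
So some $A\subseteq D$ has $\dimh Y(A)>s'$ and $\dimh X(A)<u$. We may replace $A$ by the
Borel set $D\cap X^{-1}(F)$, where $F$ is a Borel superset of $X(A)$ of the same
dimension. By \cite{Davies}, the analytic set $Y(A)$ then contains a compact set $F'$
with $s'<\dimh F'\le s$. Take the union of the sets $A\cap Y^{-1}(F')$ along a sequence
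$s'\uparrow s$. This gives a Borel set $A_1$ with $\dimh Y(A_1)=s$ and
$\dimh X(A_1)\le u$. By symmetry, there is a Borel set $A_2$ with $\dimh X(A_2)=u$ and
$\dimh Y(A_2)\le s$. The union $A_1\cup A_2$ satisfies i).
\end{proof}

When $D$ carries a sufficiently homogeneous measure, this one measure computes the
profile and no iteration is needed.

\begin{lemma}\label{lem:homog}
Let $0<s<\sigma<d'$ and $\nu\in\mc P(D)$. If $V_\sigma\nu$ is bounded on $D$ and
$\Delta_\nu(s,t)=\delta$ for every $t\in D$, then $\Delta_D(s)=\delta$.
\end{lemma}

\begin{proof}
By definition, $\Delta_D(s)\le\delta$. If $0<v<\delta$, then
$D\subseteq\bigcup_mT_m(\nu)$ by Lemma~\ref{lem:T}, so $D$ is rigid by
Proposition~\ref{prop:rigid}. Hence $\Delta_D(s)=\Psi_D(s)\ge v$.
\end{proof}

\subsection{The unit interval}

\begin{proposition}\label{prop:interval}
Let $s>0$, and assume that $\int_0^1\E|Y(t)|^{-\sigma}\,dt<\infty$ for some
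$s<\sigma<d'$. Then
\[
\Delta^{X|Y}_{[0,1]}(s)=\liminf_{r\to0}\frac{\log(g_s(r)/g_0(r))}{\log(1/r)},
\]
where $g_s(r):=\int_0^1\E\bigl[\min\{1,|Y(t)|\}^{-s};\,|X(t)|\le r\bigr]\,dt$.
\end{proposition}

\begin{proof}
Let $\mc L$ be Lebesgue measure on $[0,1]$. Then $V_\sigma\mc L$ is bounded. By
Lemma~\ref{lem:homog}, it suffices to show that $G^a_r\mc L(t)\asymp g_a(r)$ for
$a\in\{0,s\}$, uniformly in $r$ and $t$.

Let $0<\rho\le\infty$, and let $B$ be the product of a closed ball of radius $r/2$ in
$\R^d$ and a closed ball of radius $\rho/2$ in $\R^{d'}$. Apply the strong Markov
property at the first visit to $B$ in each half of $[0,1]$. This gives
\[
\int_0^1\Pb(Z(t)\in B)\,dt\le2\int_0^{1/2}\Pb(|X(t)|\le r,\ |Y(t)|\le\rho)\,dt.
\]
Cover $\R^d$ by a lattice of balls of radius $r/2$, and cover $\{|y|\le\rho\}$ by
boundedly many balls of radius $\rho/2$. The suprema of $\phi(\cdot/r)$ over the lattice
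balls have a bounded sum, so
\[
\int_0^1\E[\phi(X(t)/r);\,|Y(t)|\le\rho]\,dt
\le C\int_0^{1/2}\Pb(|X(t)|\le r,\ |Y(t)|\le\rho)\,dt.
\]
The function $\min\{1,|y|\}^{-a}$ is a positive mixture of the indicators of the sets
$\{|y|\le\rho\}$, and $\phi\ge c$ on the unit ball. Therefore, with
$w(t):=\E[\phi(X(t)/r)\min\{1,|Y(t)|\}^{-a}]$,
\[
\int_0^{1/2}w\,dt\asymp\int_0^1w\,dt\asymp g_a(r).
\]
Finally, $G^a_r\mc L(t)$ lies between $\int_0^{1/2}w$ and $2\int_0^1w$ for every
$t\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
Let $Y(t)=t$. Proposition~\ref{prop:interval} gives $\Delta^{X|Y}_{[0,1]}=L$ on $(0,1)$.
For the pair $(Y,X)$ and $0<u<\gamma$, the functions in that proposition are $g_0(h)=h$
and
\[
g_u(h)=\int_0^h\E\min\{1,|X(t)|\}^{-u}\,dt.
\]
Since $\E|X(t)|^{-u}\ge\frac12$ for small $t$, removing the minimum changes $g_u(h)$ by a
bounded factor for small $h$. Thus $\Delta^{Y|X}_{[0,1]}=L^*$ on $(0,\gamma)$. Both
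functions are of the form $\Delta_{\mc L}(\cdot,t)$, so they are continuous and
nondecreasing by Lemma~\ref{lem:convex}. Now i) follows from Theorem~\ref{thm:main} and
Pruitt's formula \eqref{eq:gamma}, and ii) follows from Corollary~\ref{cor:pairs}.
\end{proof}

\subsection{Two examples}

Let $X=(X_1,X_2)$ have independent real symmetric stable components of indices $\beta_1$
and $\beta_2$, where $1<\beta_1\le2$ and $0<\beta_2<\beta_1$. Then
\[
\Pb(|X(t)|\le r)\asymp\min\{1,rt^{-1/\beta_1}\}\min\{1,rt^{-1/\beta_2}\}
\]
and $\gamma=1+\beta_2-\beta_2/\beta_1$. Up to logarithmic factors,
$\int_0^1t^{-s}\Pb(|X(t)|\le r)\,dt$ is the larger of $r^{\beta_1(1-s)}$ and
$r^{\gamma-\beta_2s}$. Likewise, $\E|X(t)|^{-u}$ is the larger of $t^{-u/\beta_1}$ and
$t^{-1/\beta_1-(u-1)/\beta_2}$. Hence
\[
L(s)=\max\{\beta_2s,\ \gamma-\beta_1(1-s)\},\qquad
L^*(u)=\max\Bigl\{\frac u{\beta_1},\ \frac1{\beta_1}+\frac{u-1}{\beta_2}\Bigr\}.
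\]
The attainable pairs $(\dimh A,\dimh X(A))$ fill the parallelogram spanned by the vectors
$(1/\beta_1,1)$ and $(1-1/\beta_1)(1,\beta_2)$. Its upper boundary is the formula of
Hendricks \cite{H73} for fixed sets. Neither boundary is linear.

Next, let $X$ be linear Brownian motion and $Y(t)=t$. For $S\subseteq\N$, write
$S(k):=\#(S\cap[1,k])$, and let $D$ be the set of sums $\sum_{k\in S}x_k2^{-k}$ with
$x_k\in\{0,1\}$. The natural measure $\nu$ on $D$ gives mass comparable to $2^{-S(k)}$ to
every ball of radius $2^{-k}$ centred in $D$. Moreover,
$\E\phi(X(t)/r)\asymp\min\{1,rt^{-1/2}\}$. Let $0\le s<\dimh D=\liminf_kS(k)/k$ and
$r=2^{-n/2}$. Up to factors polynomial in $n$, $G^s_r\nu$ equals $2^{b_n(s)}$ on all of
$D$, where
\[
b_n(s):=\max_{k\ge0}\Bigl(ks-S(k)-\tfrac12\max\{n-k,0\}\Bigr).
\]
By Lemma~\ref{lem:homog}, almost surely, for all $0<s<\dimh D$,
\[
\inf\{\dimh X(A)\mid A\subseteq D,\ \dimh A>s\}
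=\liminf_{n\to\infty}\frac{2\,(b_n(s)-b_n(0))}n.
\]
For these sets, it was decided in \cite{BP} when no loss of dimension occurs. The formula
gives the exact loss. For $S=\N$ it reads $\max\{0,2s-1\}$, in agreement with \cite{K85}.

\section{Some remarks and perspectives}\label{sec:remarks}

$\bullet$ If $b>\beta$, then $\E|X(t)|^{-u}\ge\frac12t^{-u/b}$ for small $t$, and so
$L^*(u)\ge u/b$. Thus Theorem~\ref{thm:interval} contains the upper bound in
Theorem~\ref{thm:HP}.

\medskip
$\bullet$ By Lemma~\ref{lem:convex}, $L(s)/s$ and $L^*(u)/u$ are nondecreasing. Hence,
when $\gamma>0$, the best constants in the uniform linear bounds
\[
c_1\dimh A\le\dimh X(A)\le c_2\dimh A
\]
are $c_1=\lim_{s\to0}L(s)/s$ and $c_2=\lim_{u\to0}u/L^*(u)$. In particular, this gives
the optimal constant in a bound of the type proved in \cite{H83}, without symmetry or
transience.

\medskip
$\bullet$ Corollary~\ref{cor:pairs} concerns pairs of positive dimensions. We have not
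described the attainable pairs on the coordinate axes, nor the behaviour of Hausdorff
measures at the critical exponents.

\medskip
$\bullet$ Apart from Theorem~\ref{thm:KX} and the computations of
Section~\ref{sec:appl}, independence of increments enters only through
Lemma~\ref{lem:cover}. It would be interesting to find the uniform profiles of Gaussian
fields and of Markov processes which are not homogeneous in space, and to find the
analogue of Theorem~\ref{thm:main} for packing dimension.

\end{document}
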